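\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\art}{art}
\DeclareMathOperator{\sw}{sw}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}

\title{Rigid covers of curves with alternating monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the positive characteristic version of a conjecture of Guralnick and Shareshian. A large alternating or symmetric monodromy group of an indecomposable cover of bounded genus acts on points or on pairs, except for exactly two families of rational functions in odd characteristic, for which it acts on triples.
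\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\geq 0$. Curves are smooth, projective and connected over $k$, and a \emph{cover} is a finite separable morphism of curves. The monodromy group of a cover $X\to Y$ is the Galois group of its Galois closure, acting on a general fibre. A basic problem is to describe the groups that occur when the genus $g(X)$ is bounded (cf.\ \cite{Gur}). For $p=0$, Guralnick and Shareshian \cite{GS} conjectured, and Neftin and Zieve \cite{NZ} proved, that the only primitive actions of a large alternating or symmetric group which occur are those on points and on pairs. We answer the same question for all $p$, with no restriction on the ramification.

\begin{thm}\label{thm:main}
There are absolute constants $c,N>0$ with the following property. Let $X\to Y$ be an indecomposable cover whose monodromy group is isomorphic to $A_n$ or $S_n$, where $n\geq N$, and suppose that $g(X)<cn$. Then the monodromy action is the action on $j$-element subsets of $\{1,\ldots,n\}$ for some $j\leq 3$.

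Such a cover with $j=3$ exists if and only if $p$ is an odd prime and $n$ or $n/2$ is a power of $p$. It is then unique up to isomorphism, and $g(X)=0$.
\end{thm}

Indecomposability is not essential. Let $G=A_n$ or $S_n$ act faithfully on a curve $Z$, and put $Y=Z/G$ and $\Omega=\{1,\ldots,n\}$. Let $X_j$ be the quotient of $Z$ by the pointwise stabiliser of $j$ points of $\Omega$, and let $f\colon X_1\to Y$ be the natural cover of degree $n$. We call $f$ \emph{special} if $p$ is an odd prime and $f$ is isomorphic to one of the polynomial maps
\begin{equation}\label{eq:special}
x^2(x-1)^{q-2},\qquad x(x-1)^{2q-1}\qquad (q\geq 5\text{ a power of }p).
\end{equation}

\begin{thm}\label{thm:subgroups}
There are absolute constants $c,N>0$ such that the following hold for $n\geq N$ and every subgroup $H\leq G$.\smallskip\\
(a) If $g(Z/H)<cn^2$, then $H$ has an orbit $\Sigma\subseteq\Omega$ with $|\Sigma|\geq n-3$ and $\Alt(\Sigma)\leq H$.\smallskip\\
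(b) If $g(Z/H)<cn$, then moreover $|\Sigma|\geq n-2$ or $f$ is special.\smallskip\\
(c) $g(Z)-1\geq c|G|/n^2$.
\end{thm}

Part (c) replaces the Hurwitz bound, which fails for these groups when $p>0$. All three orders of magnitude are best possible (Remark~\ref{rem:sharp}).

\begin{rem}
For $p=0$, Theorem~\ref{thm:main} is part of \cite[Theorem~1.4]{NZ}; covers with at least five branch points were treated in \cite{GS}. The tame case follows by lifting to characteristic $0$, so the new content concerns wild ramification. The paper \cite{NZ} also lists the ramification types with $j=2$ when $p=0$. We do not attempt such a list for $p>0$.

Our method has a parallel in the proof of Marion's conjecture by Litterick and Martin \cite{LM}. There the vanishing of coinvariants on a Lie algebra gives an inequality between dimensions of conjugacy classes, the hypothesis forces equality, and equality means rigidity. Here conductors replace class dimensions, and $\mathfrak{gl}_n$, the tensor square of the permutation module, is supplemented by the tensor cube. Small genus forces near equality, and we show that near equality already determines the cover (Theorem~\ref{thm:general}). The comparison of quotients by tuple and set stabilisers comes from \cite{GS,NZ}, and Lemma~\ref{lem:large} is related to the `almost Galois' step of \cite{NZ}. Lemma~\ref{lem:two} is in the spirit of Stichtenoth's work on large automorphism groups \cite{Sti}. The covers \eqref{eq:special} come from trinomials, whose Galois groups in characteristic $p$ were studied by Abhyankar \cite{Abh}.
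\end{rem}

\section{Conductors and coinvariants}

By a \emph{local group} we mean the Galois group $A$ of a finite Galois extension of $k((t))$, with its lower ramification groups $A=A^{(0)}\geq A^{(1)}\geq\cdots$; see \cite[Chapter~IV]{Ser}. Thus $A=P\rtimes T$, where $P=A^{(1)}$ is a $p$-group and $T$ is cyclic of order prime to $p$. We call $A$ \emph{wild} if $P\neq1$, and \emph{tame} otherwise. Subgroups and quotients of $A$ are local groups, and $B^{(i)}=B\cap A^{(i)}$ for $B\leq A$. For $\sigma\neq1$, let $i(\sigma)$ be the number of $i\geq0$ with $\sigma\in A^{(i)}$. An $A$-module $V$ in characteristic $0$, with character $\chi$, has Artin conductor
\[ \art(A,V)=\sum_{i\geq0}\frac{\dim V-\dim V^{A^{(i)}}}{[A:A^{(i)}]}=\frac1{|A|}\sum_{\sigma\neq1}i(\sigma)\bigl(\chi(1)-\chi(\sigma)\bigr). \]
The Swan conductor $\sw(A,V)$ is obtained by omitting the term $i=0$, that is, by replacing $i(\sigma)$ with $i(\sigma)-1$. We identify a finite $A$-set $\Delta$ with its permutation module and write $\orb(A,\Delta)$ for the number of orbits, so that
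\[ \art(A,\Delta)=|\Delta|-\orb(A,\Delta)+\sw(A,\Delta). \]
This is at least half the number of points moved by $A$. We omit $\Delta$ when $\Delta=\Omega$.

Choose one inertia group $I\leq G$ for each branch point of $Z\to Y$. For a $\Q_\ell G$-module $V$, where $\ell\neq p$, let $V_G$ be the space of coinvariants and set
\[ d(V)=(2g(Y)-2)\dim V+\sum_I\art(I,V). \]
Weil's formula \cite[Chapter~VI, \S4]{Ser} gives
\begin{equation}\label{eq:key}
d(V)+2\dim V_G=\dim\Hom_G\bigl(V,H^1(Z,\Q_\ell)\bigr)\geq0.
\end{equation}
For a tame cover of $\PP^1$ this is Scott's inequality \cite{Sco}, and for the adjoint module it is the inequality behind \cite[Theorem~2.1]{LM}. For the permutation module on $G/H$ we have $\dim V_G=1$ and $d(V)=2g(Z/H)-2$.

For a function $\psi$ on $G$, put
\[ \langle\psi\rangle=\sum_I\frac1{|I|}\sum_{1\neq\sigma\in I}i(\sigma)\psi(\sigma),\qquad \mu=\frac{2g(Z)-2}{|G|}=2g(Y)-2+\langle1\rangle. \]
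Then a module $V$ with character $\chi$ satisfies
\begin{equation}\label{eq:mu}
d(V)=\mu\dim V-\langle\chi\rangle.
\end{equation}
For $n\geq7$ the group $A_n$ acts faithfully on no curve of genus $0$ or $1$, so $\mu>0$.

Let $\Omega_j$ be the set of $j$-tuples of distinct points of $\Omega$, and put $d_j=d(\Omega_j)=2g(X_j)-2$ for $0\leq j\leq4$. By \eqref{eq:key}, $d_j\geq-2$. Let $\phi(\sigma)$ be the number of fixed points of $\sigma$ on $\Omega$, and write $(a)_j=a(a-1)\cdots(a-j+1)$. The ramification divisor of $X_{j+1}\to X_j$ has degree
\begin{equation}\label{eq:R}
R_j=d_{j+1}-(n-j)d_j=\bigl\langle(\phi)_j(n-\phi)\bigr\rangle=\sum_I\sum_{\mathbf x}\art(I_{\mathbf x}),
\end{equation}
where $\mathbf x$ runs over representatives of the $I$-orbits on $\Omega_j$. In particular $0\leq R_j\leq d_{j+1}+2n$.

\begin{thm}\label{thm:general}
There are absolute constants $c,N>0$ such that for $n\geq N$ we have $d_4\geq cn^2$, and these three conditions are equivalent.\smallskip\\
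(a) $f$ is special.\smallskip\\
(b) $d_3=-2$.\smallskip\\
(c) $d_3<cn$.\smallskip\\
Moreover, the monodromy group of each polynomial \eqref{eq:special} contains the alternating group.
\end{thm}

We obtain absolute constants by considering a sequence of pairs $(Z,G)$ with $n\to\infty$, in which $k$ may vary. The symbols $O$, $o$ and `bounded' refer to this sequence, and $u\gg v$ means that $u\geq\varepsilon v$ for some fixed $\varepsilon>0$. We pass to subsequences freely. Thus a given nonnegative quantity is either bounded or tends to infinity, in which case we call it \emph{large}; likewise it is either $o(n)$ or $\gg n$. A group is large if its order is.

Let $\beta(\sigma)$ be the number of points of $\Omega$ in cycles of $\sigma$ of length $2$, $3$ or $4$.

\begin{lem}\label{lem:short}
If $d_3=O(n)$, then $\langle\beta\rangle=o(n)$.
\end{lem}

Lemma~\ref{lem:short} and Theorem~\ref{thm:general} are proved in Sections~\ref{sec:inertia} and~\ref{sec:pairs}. First we deduce the results of the introduction from them. Let $g_j$ be the genus of the quotient of $Z$ by the stabiliser of a $j$-element subset.

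\begin{lem}\label{lem:sets}
We have $g_4-g_3\gg n^2$. If $f$ is not special, then $g_3\gg n$.
\end{lem}

\begin{proof}
Put $B_j=\langle(\phi)_j\beta\rangle\leq R_j$. Counting the invariant subsets of $\sigma$ that are not fixed pointwise, we obtain from \eqref{eq:mu}
\[ 6(2g_3-2)=d_3-O(B_0+B_1),\qquad 24(2g_4-2)=d_4-O(nB_0+B_1+B_2). \]
Put $D=d_3+3n$. We claim that $B_0+B_1=o(D)$. If $d_3/n$ is large, this follows from $R_0+R_1\leq d_1+d_2+4n=O(n+d_3/n)$. If $d_3=O(n)$, it follows from Lemma~\ref{lem:short} and the Cauchy--Schwarz inequality $B_1^2\leq B_0(B_1+B_2)$.

If $f$ is not special, then $d_3\gg D$ by Theorem~\ref{thm:general}, so $g_3\gg n$. In every case $d_4\gg n^2$ and $d_4\geq(n-3)d_3$, so $d_4\gg nD$. Since $B_2\leq D$ and $g_3\leq g(X_3)\leq D$, we get $g_4-g_3\gg nD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subgroups}]
Part (c) holds because $\mu\geq d_4/(n)_4$.

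For (a), let $W$ be the Specht module of shape $(n-4,4)$. For $M\leq S_n$, the dimension of $W^M$ is the number of orbits of $M$ on $4$-sets minus the number on $3$-sets. By \eqref{eq:key}, $W$ has multiplicity $2(g_4-g_3)$ in $H^1(Z,\Q_\ell)$. Hence $g(Z/H)\geq g_4-g_3\gg n^2$ whenever $W^H\neq0$.

Now $W^M\neq0$ for $M=S_j\times S_{n-j}$ with $4\leq j\leq n-4$. The same holds for $M=(S_a\wr S_b)\times S_j$ with $a,b\geq2$ and $j=n-ab\leq3$. Indeed, if $r_h$ counts partitions of $h$ into at most $b$ parts of size at most $a$, then $\dim W^M=r_4-r_{3-j}\geq r_4-r_3>0$. So we may assume that $H$ acts primitively on an orbit $\Sigma$ with $|\Sigma|\geq n-3$. If the induced group contains $\Alt(\Sigma)$, then so does $H$, since $S_3$ is soluble.

Suppose it does not. By a theorem of Jordan \cite[Theorem~3.3D]{DM}, the minimal degree of the induced group tends to infinity. So $H$ has at most $6$ elements that move at most $32$ points. Let $\rho(\sigma)=|\sigma^G\cap H|/|\sigma^G|$ be the proportion of fixed points of $\sigma\neq1$ on $G/H$. If $\sigma$ moves at most $32$ points, then $\rho(\sigma)\leq1/2\leq(\phi(\sigma))_4/(n)_4$.

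Otherwise choose $x_1,\ldots,x_4$ such that the eight points $x_h,\sigma x_h$ are distinct. Conjugating $\sigma$ by $\prod_h(\sigma x_h,z_h)$, for four further points $z_h$, gives $(n-8)_4$ distinct conjugates. The quotient of any two moves at most $32$ points, so each conjugate of $H$ contains at most $6$ of them. Hence $\rho(\sigma)\leq6/(n-8)_4$. Either $H$ contains such an element $\sigma$ or $|H|\leq6$, so $[G:H]\gg n^4$. Finally $\langle1\rangle\leq R_0=o(d_4)$, and \eqref{eq:mu} gives
\[ \frac{2g(Z/H)-2}{[G:H]}=\mu-\langle\rho\rangle\geq\frac{d_4}{(n)_4}-\frac{6\langle1\rangle}{(n-8)_4}\gg\frac1{n^2}. \]
This proves (a). If $|\Sigma|=n-3$ then $g(Z/H)\geq g_3$, so (b) follows from Lemma~\ref{lem:sets}.
\end{proof}

To obtain Theorem~\ref{thm:main}, write $X=Z/H$ with $Z$ the Galois closure. Then $H$ is maximal and does not contain $A_n$, so it is the stabiliser of $\Omega\setminus\Sigma$. If $j=3$ then $f$ is special, and $n$ determines which polynomial \eqref{eq:special} it is. Existence and rationality follow from Theorem~\ref{thm:general}.

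\section{Inertia groups}\label{sec:inertia}

We need three lemmas that do not involve $Z$.

\begin{lem}\label{lem:local}
Let $A=P\rtimes T$ be a local group, $\Delta$ a finite $A$-set, and $O=Ax$ a transitive $A$-set.\smallskip\\
(a) If $P$ acts nontrivially on $O$, then $\sw(A,O)$ is a positive integer prime to $p$.\smallskip\\
(b) We have
\begin{align*}
\sw(A_x,\Delta)&=\sw(A,O\times\Delta)-|\Delta|\sw(A,O)\\
&=\sum_{i\geq1}\frac{\orb(A^{(i)},O)}{[A:A^{(i)}]}\bigl(|\Delta|-\orb(A_x^{(i)},\Delta)\bigr).
\end{align*}
This equals $|O|\sw(A,\Delta)$ if $P$ acts trivially on $O$.\smallskip\\
(c) $|T|$ divides $i([A^{(i)}:A^{(i+1)}]-1)$ for all $i\geq1$. If $P\neq1$, then
\[ \sw(A,\Delta)\geq(|\Delta|-\orb(P,\Delta))/(|P|-1). \]
(d) $\orb(T,\Delta)\leq\orb(A,\Delta)+\sw(A,\Delta)$.
\end{lem}

\begin{proof}
(a) Let $k((\pi))$ be the fixed field of $A_x$. Then $dt/d\pi$ has order $|O|-1+\sw(A,O)$. The order of a derivative is never $-1$ modulo $p$, and $p$ divides $|O|$.

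(b) The first equality is Frobenius reciprocity in the character formula for $\sw$. The second holds because $\orb(A^{(i)},O)=[A:A^{(i)}]/[A_x:A_x^{(i)}]$.

(c) The group $A^{(i)}/A^{(i+1)}$ embeds in $k$, and $T$ acts on it through the $i$th power of a faithful character \cite[Chapter~IV, Proposition~9]{Ser}. This gives the divisibility. Applied to the largest $i$ with $A^{(i)}=P$, it gives $i/|T|\geq1/(|P|-1)$.

(d) By the Katz--Gabber theorem \cite[Theorem~1.4.1]{Kat}, there is a connected $A$-cover of $\PP^1$ whose inertia group over $\infty$ is $A$ with the given filtration, whose inertia group over $0$ is $T$, and which is unramified elsewhere. Apply \eqref{eq:key}, which holds for any finite group, to this cover and $V=\Delta$.
\end{proof}

Put $\delta(A)=\art(A,A)/|A|$. Then $\delta(A)=1-1/|A|$ if $A$ is tame, while for wild $A$,
\begin{equation}\label{eq:delta}
\delta(A)=1+\frac1{|A|}\Bigl(\sum_{i\geq1}(|A^{(i)}|-1)-1\Bigr)\geq1+\frac{1-2/|P|}{|T|}.
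\end{equation}
The sum in \eqref{eq:delta} equals $|T|\sw(A,A/T)$. It is a multiple of $|T|$ and at least $|P|-1$, so it is large if $A$ is large, and it equals $1$ only if $|A|=2$.

\begin{lem}\label{lem:two}
Let $A=P\rtimes T$ be wild, let $e\geq1$ be prime to $p$, and put $\lambda=\delta(A)-1-1/e$.\smallskip\\
(a) If $\lambda=0$, then $e=|T|$ and $|A|\leq24$.\smallskip\\
(b) If $\lambda>0$ and $|P|\geq10$, then $\lambda\geq1/(6|P|(|P|+1))$. If also $\lambda|A|<1/2$, then $1\neq A^{(2)}\neq P$.
\end{lem}

\begin{proof}
Put $m=|T|$, $s=\sw(A,A/T)$ and $\nu=es-|P|$. Then $\lambda|A|=\nu m/e-1$.

If $\lambda=0$, then $\nu$ divides $e$ and hence $|P|$. So $\nu=1$ and $e=m$. The Katz--Gabber curve of $A$ then has genus $1$, and $A$ fixes a point on it, so $|A|\leq24$.

Let $\lambda>0$, so that $\nu\geq1$. If $\lambda|A|\geq1/2$, then $3\lambda\geq\nu/(e|P|)\geq1/(|P|(|P|+1))$, because $e\leq|P|+\nu$. Now suppose $\lambda|A|<1/2$, and put $\gamma=\sum_{i\geq2}(|A^{(i)}|-1)$. Since $ms=|P|-1+\gamma$,
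\[ m(|P|+\nu)=e(|P|-1+\gamma). \]
If $\nu\geq2$ this gives $\nu m/e\geq2(|P|-1)/(|P|+2)\geq3/2$, a contradiction. So $\nu=1$ and $\gamma-2=(|P|+1)\lambda|A|$. Hence $2<\gamma<|P|-1$, which shows that $1\neq A^{(2)}\neq P$. Lemma~\ref{lem:local}(c), applied to the last nontrivial $A^{(i)}$, gives $m\leq2\gamma$. Thus $\gamma-2\geq\gamma/3\geq m/6$, and the bound follows.
\end{proof}

\begin{lem}\label{lem:support}
Let a finite group $I$ be transitive on $O$, let $J$ be normal in $I$, and let $x,y\in O$. If $J_{xy}$ acts nontrivially on $O$, then it moves at least $|O|/3$ points.
\end{lem}

\begin{proof}
Let $\sigma\in J_{xy}$ move a proportion $\theta>0$ of $O$, and let $J_{xy}$ fix a proportion $\eta$. If $z$ is fixed by $J_{xy}$, then any conjugate of $\sigma$ that moves $z$ must move $x$ or $y$. Count pairs consisting of such a point $z$ and a conjugate moving it. This gives $\eta\theta\leq2\theta^2$. Also $\eta\leq1-\theta$, so $\eta\leq2/3$.
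\end{proof}

We shall also use the following standard fact. A nontrivial normal $p$-subgroup of a primitive group is regular and elementary abelian. Consequently, if $I=P\rtimes T$ is transitive and $\Delta\subset\Delta'$ are consecutive blocks in a maximal chain, then the stabiliser of $\Delta$ in $P$ preserves every translate of $\Delta$ inside $\Delta'$.

\medskip
\emph{For the rest of this section assume that $d_3=O(n)$.} By \eqref{eq:R},
\[ d_2=O(1),\qquad d_1\leq0,\qquad R_0\leq2n,\qquad R_1\leq2n+O(1),\qquad R_2=O(n). \]
Also $Y=\PP^1$, since otherwise $g(Y)=1$ and $R_0=0$, giving $\mu=0$. An \emph{orbital} of an inertia group is one of its orbits on $\Omega_2$.

\begin{lem}\label{lem:basic}
Let $I$ be one of the inertia groups.\smallskip\\
(a) $I$ has $O(1)$ fixed points. If $I$ is wild, then $\art(I,\Omega_2)\geq(n)_2-O(1)$.\smallskip\\
(b) If $A=I$ or $A=I_x$, and $A$ is large, then $\orb(A)=o(n)$.\smallskip\\
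(c) If $I$ is tame, then $|I|=O(n)$.\smallskip\\
(d) If $|I|=O(n)$, then $I$ has a normal subgroup $K(I)$ moving $O(1)$ points, such that $\phi(\sigma)=O(\sqrt n)$ for $\sigma\in I\setminus K(I)$. If $K(I)\neq1$, then $|I|\gg n$.
\end{lem}

\begin{proof}
(a) If $I$ has $a$ fixed points, then $(a)_2(n-a)/2\leq R_2$, so $a=O(1)$. Suppose that $P=I^{(1)}\neq1$ has $a'$ fixed points. By Lemma~\ref{lem:local}(a),(b), an orbital $O$ on which $P$ is trivial contributes at least $|O|$ to $R_2$. Hence $a'=O(\sqrt n)$. Each such orbital also contributes at least $(n-a')/2$, so there are $O(1)$ of them. Every other orbital satisfies $\art(I,O)\geq|O|$.

(b) If $\orb(A)\gg n$, then $A$ has $\gg n$ orbits of bounded length. As $R_1+R_2=O(n)$, one of them contains a point $y$ with $\art(A_y)=O(1)$. Then $A_y$, and hence $A$, has bounded order.

(c) Suppose $|I|/n$ is large. By (b), $I$ has a large orbit $Ix$, and $\art(I_x)=n-o(n)$. As $I$ is cyclic, it has $|Ix|-1$ orbitals inside $Ix$, all with stabiliser $I_x$. This contradicts $R_2=O(n)$.

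(d) We have $\sum_{\sigma\in I}(\phi(\sigma))_2(n-\phi(\sigma))\leq|I|R_2=O(n^2)$. So each $\sigma$ either fixes $O(\sqrt n)$ points or moves $O(1)$ points. There are $O(|I|/n)$ nontrivial elements of the second kind, and together with $1$ they form the required subgroup.
\end{proof}

By (a) and the bound on $R_0$, there are at most four branch points.

\begin{lem}\label{lem:large}
For some inertia group $I$, the ratio $|I|/n$ is large.
\end{lem}

\begin{proof}
Suppose that all inertia groups have order $O(n)$. Put $\bar I=I/K(I)$, which is nontrivial, and $\bar\mu=-2+\sum_I\delta(\bar I)$. By \cite[Chapter~IV, Proposition~3]{Ser}, $\delta(\bar I)=|I|^{-1}\sum_{\sigma\notin K(I)}i(\sigma)$. Hence $\bar\mu=\mu-\langle\kappa\rangle$, where $\kappa$ is the indicator function of the union of the groups $K(I)$. On nontrivial elements of inertia groups,
\[ \bigl|\kappa-(\phi)_2/(n)_2\bigr|=O\bigl(n^{-3}(\phi)_2(n-\phi)\bigr). \]
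So $\bar\mu=d_2/(n)_2+O(R_2/n^3)=O(n^{-2})$.

If every $\bar I$ is bounded, then every $K(I)$ is trivial, and $\bar\mu=\mu$ is positive with bounded denominator. This is impossible, so some $\bar I$ is large. If all $\bar I$ are tame, then $\bar\mu=o(1)$ forces their orders to be $(e,e')$ or $(e,2,2)$. In both cases $\bar\mu\leq-1/e$, which is impossible as $e=O(n)$.

So some $\bar I$ is wild. If there are two wild groups, or at least three groups, then the list consists of two wild groups, or of one wild group and two tame groups of order $2$. In either case some wild group $A$ is large, and \eqref{eq:delta} gives $\bar\mu\geq1/|A|\gg1/n$.

This leaves one wild group $A$ and at most one tame group, of order $e$; put $e=1$ if there is none. Suppose that $e\gg n$. Then $\delta(A)-1=1/e+O(n^{-2})$ is positive and $O(1/n)$. As $|A|=O(n)$, the sum in \eqref{eq:delta} is bounded. So $A$ is bounded, which is absurd. Thus $e=o(n)$, and the integer $e|A|\bar\mu$ is $o(1)$, hence zero. By Lemma~\ref{lem:two}(a) both groups are bounded, a contradiction.
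\end{proof}

Fix such an $I=P\rtimes T$; it is wild by Lemma~\ref{lem:basic}(c). For $j=0,1,2$, let $s_j=\sum_{\mathbf x}\sw(I_{\mathbf x})\leq R_j$, summed over representatives of the $I$-orbits on $\Omega_j$.

\begin{lem}\label{lem:structure}
We have $X_1=\PP^1$ and $\orb(I)\leq2$. There is exactly one other branch point, and its inertia group $C$ is tame and large. The numbers $\orb(I_x)$ $(x\in\Omega)$, $\orb(C)$, $s_0$ and $s_1$ are $o(n)$, and
\begin{align}
s_0&=\orb(I)+\orb(C)-2,\label{eq:one}\\
d_2&=(n-1)s_0+s_1-\orb(I,\Omega_2)-\orb(C,\Omega_2).\label{eq:two}
\end{align}
\end{lem}

\begin{proof}
Every $I_x$ is large, so $\orb(I_x)=o(n)$, and $I$ contributes $(n-o(n))\orb(I)+s_1$ to $R_1$. Therefore $d_1=-2$, $\orb(I)\leq2$ and $\orb(I,\Omega_2)=o(n)$. The character formula gives $\sw(I,\Omega_2)=(n-1)s_0+s_1$, so $\art(I,\Omega_2)\geq(n)_2+n-o(n)$.

The conductors of $\Omega_2$ at all branch points add up to $2(n)_2+O(1)$. By Lemma~\ref{lem:basic}(a), each is at least $(n)_2/2-O(1)$, and each wild one is at least $(n)_2-O(1)$. So there is at most one other branch point, and it is tame. Let $C$ be its inertia group, with $C=1$ if there is none. Then \eqref{eq:one} and \eqref{eq:two} are the formulas defining $d_1$ and $d_2$.

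Next we show that $s_1=o(n)$. If $\orb(I)=2$, this follows from $R_1\leq2n+O(1)$. Suppose $I$ is transitive, and take a maximal chain of blocks containing $x$. Each bounded orbit of $I_x$ on $\Omega\setminus\{x\}$ contributes at least $n-o(n)$ to $R_2$. So the chain has consecutive members $\Delta\subset\Delta'$ with $\Delta$ bounded and $\Delta'$ large.

Let $J=I^{(i)}$, where $i\geq1$ and $J_x\neq1$, and let $J'$ be the stabiliser of $\Delta$ in $J$. For each $y\in\Delta'$, the group $J_y$ lies in $J'$ with index at most $|\Delta|$. If $|J_x|>|\Delta|$, then $J_{xy}\neq1$ for all $y\in\Delta'$. Otherwise $|J'|\leq|\Delta|^2$. In that case the map $y\mapsto J_y$ on $\Delta'$ has boundedly many fibres, all of one size, so $J_y=J_x$ for $\gg|\Delta'|$ points $y$. In both cases $J_x$ has $\gg|\Delta'|$ orbits with $J_{xy}\neq1$, uniformly in $i$. For each of them $n-\orb(J_{xy})\geq n/6$, by Lemma~\ref{lem:support}. Now Lemma~\ref{lem:local}(b), applied to $I_x$, gives $s_2\gg|\Delta'|s_1$. Hence $s_1=o(n)$.

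Finally, suppose that $e=|C|$ is bounded. As $R_2=O(n)$, nontrivial elements of $C$ have $O(1)$ fixed points, so $\orb(C,\Omega_2)=(n)_2/e+O(1)$. Then \eqref{eq:two} forces $es_0=n$. By Lemma~\ref{lem:local}(a), no orbit $O$ of $I$ satisfies $e\sw(I,O)=|O|$. So $I$ has two orbits $O$ and $O'$, with $e\sw(I,O)\geq|O|+1$ and $e\sw(I,O')\leq|O'|-1$. For $y\in O'$, Lemma~\ref{lem:local}(b) gives
\[ s_1\geq\sw(I_y,O)\geq|O'|\sw(I,O)-|O|\sw(I,O')\geq n/e, \]
a contradiction. So $C$ is large, and $\orb(C)$ and $s_0$ are $o(n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
Since $\beta\leq n-\phi$, the number $\langle\beta\rangle$ is at most $s_0$ plus the averages of $\beta$ over $I$ and over $C$. The $p'$-part of $\sigma\in I$ is conjugate to the element $\tau\in T$ in the coset $\sigma P$, so $\beta(\sigma)\leq\phi(\tau^{12})$. The average over $I$ is therefore at most $12\orb(T)$, which is $o(n)$ by Lemma~\ref{lem:local}(d). Similarly, the average over $C$ is at most $12\orb(C)=o(n)$.
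\end{proof}

\section{Stabilisers of pairs}\label{sec:pairs}

\emph{In Lemmas~\ref{lem:transitive}--\ref{lem:second} we assume that $d_3=o(n)$}, and keep the notation of Lemma~\ref{lem:structure}. Define the \emph{weight} of an orbital of $I$ or $C$ to be $\art(B)/n$, where $B$ is the stabiliser of one of its members. By \eqref{eq:R}, the total weight is
\begin{equation}\label{eq:budget}
R_2/n=-d_2+o(1)\leq2+o(1).
\end{equation}

Write $I_x=P_x\rtimes T_x$. Then $\orb(T_x)=o(n)$ by Lemma~\ref{lem:local}(d). Let $m_x=[I:PT_x]$ be the number of $P$-orbits in $Ix$. The normal subgroup $PT_x$ preserves each of these. By conjugacy of complements, $T_x$ fixes a point in each of them. Thus:
\begin{equation}\label{eq:other}
\text{each $P$-orbit in $Ix$ other than $Px$ yields an orbital of weight at least $1-o(1)$.}
\end{equation}
These orbitals are distinct, so $m_x\leq3$.

\begin{lem}\label{lem:transitive}
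The group $I$ is transitive on $\Omega$.
\end{lem}

\begin{proof}
Suppose it has orbits $O$ and $O'$, with $|O|\geq|O'|$. Choose $x\in O$ and $y\in O'$ with $T_x,T_y\leq T$. Then $T_x\cap T_y$ has index at most $3$ in $T_x$, so it has $o(n)$ orbits. The orbitals of $(x,y)$ and $(y,x)$ therefore have weight at least $1-o(1)$ each. All other orbitals have total weight $o(1)$.

By \eqref{eq:other}, $P$ is transitive on $O$ and on $O'$. By Lemma~\ref{lem:support}, an element of $I$ fixing two points of $O$ is trivial on $O$. A point stabiliser in a transitive $p$-group of degree greater than $1$ fixes a second point, so $P_x$ is trivial on $O$.

If $|O'|>1$, then $P_y$ fixes two points of $O'$ and hence moves $o(n)$ points. It is therefore trivial on $O$, which forces $|O'|=|O|$. By symmetry, an element fixing two points of $O'$ is trivial on $O'$. An element fixing two points of either orbit moves $o(n)$ points, and so is trivial on both. Whether or not $|O'|=1$, we conclude that $|P|=|O|$ and that nontrivial elements of $I$ fix at most two points.

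If $K(C)\neq1$, then $C$ contributes $\gg n^2/|C|\gg n$ to $R_2$, which is impossible. So any nontrivial two-point stabiliser in $C$ would give weight at least $1/2-o(1)$, and there is none. Now \eqref{eq:mu} gives $d_3=(n)_3\mu$. By Lemma~\ref{lem:two}(b) this is $\gg n$, a contradiction.
\end{proof}

We may now choose coordinates so that $f$ is a polynomial, with inertia groups $I$ over $\infty$ and $C$ over $0$. Note that $p$ divides $n$.

\begin{lem}\label{lem:first}
One of the following holds.\smallskip\\
(a) $f$ is isomorphic to the first polynomial in \eqref{eq:special}, and $R_3\gg n^2$.\smallskip\\
(b) $C$ fixes one point and acts semiregularly on the others.
\end{lem}

\begin{proof}
Put $K=K(C)$ and $\bar e=|C/K|$, and call an orbit of $C$ \emph{full} if its stabiliser is $K$. By Lemma~\ref{lem:structure}, $C$ contributes $n+o(n)$ to $R_1$. By Lemma~\ref{lem:basic}(d), the full orbits contribute $O(1)$ in total. Any other orbit has length $j\leq\bar e/2$ and contributes $n(1-j/\bar e)+o(n)$.

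Suppose there are two such orbits. Then both have length $\bar e/2$, and \eqref{eq:one} gives $n=\bar es_0$. This is impossible, as $\bar e$ and $s_0$ are prime to $p$. So there is just one, of length $j=o(\bar e)$, and there are $s_0$ full orbits. If $j=1$ we have (b).

Let $j\geq2$. If $K=1$, then $j$ divides all orbit lengths and $f$ is a $j$th power, contrary to the primitivity of $G$. So $K$ moves exactly the $j$ points of the short orbit, and $j$ is bounded. Pairs in this orbit form $j-1$ orbitals of weight $1-o(1)$. Pairs outside it form $s_0(n-j-1)$ orbitals with stabiliser $K$, and $\art(K)\geq j/2$. By \eqref{eq:budget}, $j-1+s_0j/2\leq2$. Hence $j=2$ and $s_0=1$, and the orbitals of $I$ have total weight $o(1)$.

By \eqref{eq:other} and Lemma~\ref{lem:support}, $P$ is regular on $\Omega$, so $n$ is a power of $p$. Also $p$ is odd, since $|C|$ is even. The zeros of $f$ have multiplicities $2$ and $n-2$, so $f$ is as in (a). The transposition in $C$ contributes $2(n-2)_3/|C|\gg n^2$ to $R_3$.
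\end{proof}

\emph{In the next two lemmas we assume case (b).} Fix $x\in\Omega$ and put $A=I_x$. We identify the orbitals of $I$ with the orbits of $A$ on $\Omega\setminus\{x\}$. The orbitals of $C$ have weight $0$. By Lemma~\ref{lem:support}, every non-regular orbit of $A$ has weight at least $1/6$, so there are at most $12$ of them.

The cover $Z\to X_1=\PP^1$ has just two branch points, with inertia groups $A$ and $C$. Its group is not cyclic, so $P_x\neq1$. As $P_x$ is normal in $A$ and fixes a second point, $I$ has at least two orbitals. Since $\orb(C,\Omega_2)=ns_0$, equation \eqref{eq:two} gives
\begin{equation}\label{eq:s1}
s_1=s_0+\orb(I,\Omega_2)+d_2\geq s_0.
\end{equation}

\begin{lem}\label{lem:long}
Some non-regular orbit of $A$ has length $\gg n$.
\end{lem}

\begin{proof}
Suppose not. Then $A$ has a regular orbit, and nontrivial elements of $I$ fix $o(n)$ points. So the orbit of $y$ has weight $(1-o(1))\delta(A_y)$. Applying the Riemann--Hurwitz formula to $Z\to X_2$, and using \eqref{eq:budget}, we get
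\[ (n)_2\,\mu=d_2+\sum_y\delta(A_y)=o(1). \]
As $s_1=o(n)$, Lemma~\ref{lem:local}(c) shows that $P_x$ is large. Hence $\orb(P_x)=o(n)$. Now $\lambda=\delta(A)-1-1/|C|$ equals $n\mu$, and $|A|\leq n$, so $0<\lambda|A|=o(1)$. Put $m=|T_x|$ and $q_0=[P_x:A^{(2)}]$. By Lemmas~\ref{lem:two}(b) and~\ref{lem:local}(c),
\[ 1<q_0<|P_x|\qquad\text{and}\qquad m\mid q_0-1. \]

Take a maximal chain of $I$-blocks $\{x\}=\Delta_0\subset\Delta_1\subset\cdots\subset Px$, and put $q_h=|\Delta_h|/|\Delta_{h-1}|$ for $h\geq1$. These are powers of $p$. The group $P_x$ fixes $\Delta_1$ pointwise, and $s_1\geq(n-o(n))/m$. By Lemma~\ref{lem:local}(b), the orbits in $\Delta_1\setminus\Delta_0$ have total weight at least $(1-o(1))(1+(q_1-1)/m)$. Hence $q_1\leq q_0<|P_x|$.

Since $P_x$ has a regular orbit, $|Px|\geq|P_x|$, so $\Delta_2$ exists. The orbits of $P_x$ on $\Delta_2$ have length at most $q_1$, so $A_y$ is wild for every $y\in\Delta_2$. By \eqref{eq:delta} and \eqref{eq:budget}, the sets $\Delta_1\setminus\Delta_0$ and $\Delta_2\setminus\Delta_1$ are single orbits of $A$, they are the only non-regular ones, and each has $\delta(A_y)=1+o(1)$.

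For $h=1,2$, it follows that $T_x$ is transitive on the $q_h-1$ other translates of $\Delta_{h-1}$ in $\Delta_h$. So $q_h-1$ divides $m$, and $q_0$ is a power of $q_h$. For $y\in\Delta_h\setminus\Delta_{h-1}$, inequality \eqref{eq:delta} gives
\[ (1-2/|P_{xy}|)(q_h-1)/m=o(1). \]
With $h=1$ this shows that $q_1=o(q_0)$. With $h=2$ we then know that $|P_{xy}|\geq|P_x|/q_1$ is large, so $q_2=o(q_0)$. Therefore $q_1^2,q_2^2\leq q_0$, and $|\Delta_2|=q_1q_2<|P_x|$. But $P_x$ is semiregular on $Px\setminus\Delta_2$ and $|P_x|$ divides $|Px|$, so $|P_x|$ divides $|\Delta_2|$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:second}
The cover $f$ is isomorphic to the second polynomial in \eqref{eq:special}, and $R_3\gg n^2$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:long}, $|A|\gg n$, so $A$ has boundedly many orbits. If $y$ lies in an orbit of length $o(n)$, then $\orb(A_y)=o(n)$, and that orbit has weight at least $1-o(1)$. The orbit in Lemma~\ref{lem:long} has weight at least $1/6$. So $A$ has at most one orbit of length $o(n)$ on $\Omega\setminus\{x\}$.

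Let $\Delta$ be an $I$-block maximal subject to $x\in\Delta\subsetneq Px$, and let $\mathcal B$ be the set of its translates. Put $b=|\Delta|$ and $r=|Px|/b$. The character formula for $\sw$ gives
\begin{equation}\label{eq:blocks}
s_0\geq b\sw(I,\mathcal B)\geq b.
\end{equation}
Thus $b=o(n)$, and $r$ is large.

\smallskip
\emph{Suppose that $b=1$.} Then $P_x$ fixes $Px$ pointwise, so $m_x\geq2$, and $Px\setminus\{x\}$ carries weight at least $1/6$. By \eqref{eq:other}, $m_x=2$. So $p$ is odd and $n=2r$. The group $PT_x$ is primitive on the second $P$-orbit, so its normal subgroup $P_x$ is transitive there. By Lemma~\ref{lem:local}(b), $Px\setminus\{x\}$ in fact carries weight at least $(r-1)(1+s_1)/n$. Now \eqref{eq:budget}, \eqref{eq:other} and \eqref{eq:s1} give $s_1=s_0=1$. So the zeros of $f$ have multiplicities $1$ and $2r-1$, as required. Triples in $Px$ contribute at least $(r-1)(r-2)s_1\gg n^2$ to $R_3$, again by Lemma~\ref{lem:local}(b).

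\smallskip
\emph{Suppose that $b>1$.} We derive a contradiction. The set $\Delta\setminus\{x\}$ is the unique short orbit of $A$. So the stabiliser of $\Delta$ is $2$-transitive on it, and $P_x$ fixes $\Delta$ pointwise. The short orbit has weight at least
\begin{equation}\label{eq:shortorbit}
1+(b-1)s_1/n-o(1).
\end{equation}
If $m_x\geq2$, then \eqref{eq:other} forces all orbits of $A$ in $Px\setminus\Delta$ to be regular, so $|P_x|\leq b$. Lemmas~\ref{lem:local}(c) and~\ref{lem:support} then give $(b-1)s_1\geq n/6$, and the total weight is too big. Hence $P$ is transitive and $|\mathcal B|=r$. The kernel of $P$ on $\mathcal B$ contains $P_x$. It induces a regular elementary abelian group on each block, so it is itself elementary abelian.

Let $i\geq1$ be maximal with $A^{(i)}\neq1$. Put $J=I^{(i)}$, so that $J_x=A^{(i)}$, and put $v=\sum_{h=1}^i1/[A:A^{(h)}]$. Then
\[ v(n-\orb(J_x))\leq s_1\leq vn. \]

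Assume first that $J_x$ is semiregular outside $\Delta$, so that $|J_x|\leq b$. Choose a $T_x$-invariant complement $U$ to $J_x$ in $P_x$. Then $\sw(A,A/UT_x)=v(|J_x|-1)$ is a positive integer. Hence
\[ s_1\geq v(n-b)(1-1/|J_x|)\geq(n-b)/b. \]
As $s_1=o(n)$, the number $b$ is large, and \eqref{eq:shortorbit} is at least $2-o(1)$. This leaves no weight for the orbit in Lemma~\ref{lem:long}.

So $J_{xy}\neq1$ for some $y\notin\Delta$. Choose such a $y$ with $|J_{xy}|$ maximal. The fixed points of $J_{xy}$ form a union of blocks; let $\Phi\subset\mathcal B$ be the set of these blocks, so that $2\leq|\Phi|<r$. By maximality, $J_{xy}$ is the pointwise stabiliser in $J$ of any two members of $\Phi$. Distinct $I$-translates of $\Phi$ therefore share at most one member. As $I$ is primitive on $\mathcal B$, every member of $\Phi$ lies in a second translate. Taking the union of these $|\Phi|$ translates gives $r\geq|\Phi|^2-\binom{|\Phi|}2$. Thus $|\Phi|=o(r)$, and
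\[ n-\orb(J_{xy})\geq(1-1/p)n-o(n). \]

The cyclic group $T_x$ acts irreducibly on $\mathcal B$, viewed as a vector space with origin $\Delta$. So its orbits on $\mathcal B\setminus\{\Delta\}$ have a common length $t$. By \eqref{eq:s1}, \eqref{eq:blocks} and Lemma~\ref{lem:local}(d),
\[ vn\geq s_1\geq s_0\geq b(r-1)/t, \]
so $tv\geq1-o(1)$. For $h\geq1$, the group $A^{(h)}$ has at least $t$ orbits on $Ay$. By Lemma~\ref{lem:local}(b), the orbit $Ay$ has weight at least
\[ (1+tv)(n-\orb(J_{xy}))/n\geq2(1-1/p)-o(1). \]
Together with \eqref{eq:shortorbit} and \eqref{eq:budget}, this forces $p=2$ and $d_2=-2$, and shows that $I$ has exactly two non-regular orbitals. They have different sizes, so each is preserved by $(y,z)\mapsto(z,y)$. They therefore give two fixed points of the corresponding involution of $X_2=\PP^1$. But in characteristic $2$ an involution of $\PP^1$ has only one fixed point.
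\end{proof}

It remains to examine the special covers.

\begin{lem}\label{lem:examples}
Each polynomial \eqref{eq:special} has monodromy group containing $A_n$, and its curve $X_3$ is rational.
\end{lem}

\begin{proof}
Differentiation shows that the only branch points are $0$ and $\infty$, and the ramification over $0$ is tame. In the first case the monodromy group $G$ contains an element of cycle type $(q-2,2)$, and hence a transposition. A block of size greater than $1$ meeting the $2$-cycle must contain it. This block has odd size and is invariant under the given element, so it is $\Omega$. Thus $G$ is primitive, and $G=S_q$.

In the second case $G$ contains an $(n-1)$-cycle, so it is $2$-transitive. By \cite[Theorem~1.2]{Jon}, a primitive group containing such a cycle either contains $A_n$, or has prime power degree or degree $12$ or $24$, or lies in $\mathrm{PGL}_2(n-1)$ acting on the projective line. As $n=2q$, it suffices to find a nontrivial element with three fixed points. If $P_x=1$, then $Z\to X_1$ is tame with two branch points, so $G_x$ is cyclic. Then $G$ is sharply $2$-transitive, which is impossible as $n$ is not a prime power. So $P_x\neq1$, and it fixes at least $p\geq3$ points.

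Let $x_1,x_2,x_3$ be distinct roots of $f(x)=t$, with $t$ transcendental, and put $w_h=x_h/(x_h-1)$. Then $k(X_3)=k(w_1,w_2,w_3)$. In the first case put $s=1/t$ and $z_h=w_h$. In the second choose $s$ with $s^2=1/t$, and put $z_h=(w_h^q-1)/s$, so that $z_h^2=w_h$. Then, respectively,
\[ z_h^q=sz_h^2+1,\qquad z_h^{2q}=sz_h+1. \]
Put $a=(z_1-z_2)/(z_1-z_3)$ and $a'=(z_1+z_2)/(z_1+z_3)$. Subtracting the equations in pairs gives $a^q=aa'$ and $(aa')^q=a$ respectively. So $k(a,a')=k(u)$, where $u=a$ or $u=aa'$. Since $a\neq1$, the definitions of $a$ and $a'$ are independent linear equations in $z_1,z_2,z_3$. Hence all ratios $z_h/z_1$ lie in $k(u)$. With $\rho=z_2/z_1\neq\pm1$, eliminating $s$ gives, respectively,
\[ w_1^q(\rho^q-\rho^2)=1-\rho^2,\qquad w_1^q(\rho^{2q}-\rho)=1-\rho. \]
So $k(X_3)^q\subseteq k(u)$, and $X_3$ is rational by L\"uroth's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
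Lemma~\ref{lem:examples} gives the final assertion and shows that (a) implies (b). Clearly (b) implies (c). If (c) implied (a) for no choice of $c$ and $N$, there would be a sequence of non-special covers with $d_3=o(n)$. This contradicts Lemmas~\ref{lem:first} and~\ref{lem:second}. Finally, a sequence with $d_4=o(n^2)$ would have $d_3=o(n)$. The same lemmas would then give $d_4=(n-3)d_3+R_3\gg n^2$, a contradiction.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $p$ be an odd prime such that $p+1$ is not a power of $2$, and take $f=x^2(x-1)^p$, of degree $n=p+2$. Its monodromy group is transitive and contains a $p$-cycle, so it is primitive. By \cite[Theorem~1.2]{Jon}, a primitive group containing an $(n-2)$-cycle contains $A_n$ unless $n-1$ is a prime power. Hence $G\geq A_n$. The only branch points are $\infty$, with tame inertia group of order $n$, and $0$, with $|P|=p$ and $\sw(I,I/T)=1$. So $\mu<1/p-1/n=2/(pn)$. Since $2g(Z/H)-2\leq\mu[G:H]$, we get $g_3=O(n)$, $g_4=O(n^2)$ and $g(Z)=O(|G|/n^2)$. Thus no part of Theorem~\ref{thm:subgroups} can be improved by more than a constant factor. By contrast, $g_3\gg n^2$ in characteristic $0$ \cite[Theorem~3.1]{NZ}.
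\end{rem}

\end{document}
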